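# List decoding of noisy free-fermion states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fitting a simple model to a complicated signal is a basic task in both coding theory and many-body physics. For fermions, the simple models are the Slater determinants and, more generally, the pure Gaussian states. In this paper we show how to find the closest one at any fidelity. That is, given copies of an arbitrary state on $n$ modes whose best fidelity with a Gaussian state is $\mathrm{OPT}\ge 1/k$, we find a Gaussian state of fidelity at least $\mathrm{OPT}-\epsilon$, using $\mathrm{poly}(n/\epsilon)$ copies and time $2^{\mathrm{poly}(k)}\mathrm{poly}(n/\epsilon)$. The same bound holds for Slater determinants, where the best previous time was exponential in the number of particles. It also holds for product states, where time polynomial in $1/\epsilon$ was known only at high fidelity. This answers questions of Paul, Zhao and Dai and of Bakshi et al. One step of the algorithm adapts the extend-and-prune search used in the Hankel list decoder of Calderbank, Gilbert and Strauss to noncommuting observables.

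## 1. Introduction

Decoding and state tomography ask much the same question. We have limited access to an exponentially long vector, and we want a structured vector that correlates well with it. When no assumption is made on the input, the quantum problem is called *agnostic tomography* [GIKL24]. We are given copies of a state $\rho$ and a dictionary of pure states, and we must find a member $\varphi$ whose fidelity $\langle\varphi,\rho\varphi\rangle$ is within $\epsilon$ of the best value, $\mathrm{OPT}$. Polynomially many copies suffice for all the dictionaries considered here. The difficulty is the running time.

For a system of $n$ fermionic modes, the basic dictionaries are the Slater determinants and the Gaussian states. They are the states of Hartree–Fock and BCS theory, and they include the product states of qudits as a special case. A Gaussian state is determined by its covariance matrix, which is easy to estimate. This estimate tolerates very little noise, however. Mixing in a fraction $p$ of another state can move the covariance matrix by order $p\sqrt n$ in Euclidean norm, and we need it to within a small constant.

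Paul, Zhao and Dai [PZD26] find the closest Slater determinant in time exponential in the number of particles. They ask whether subexponential time is possible, and they pose the problem for general Gaussian states. For product states, Bakshi et al. [BBK+25] achieve time $n^{\mathrm{poly}(1/\epsilon)}$ in general and $\mathrm{poly}(n/\epsilon)$ when $\mathrm{OPT}>5/6+\epsilon$. They ask how far the threshold $5/6$ can be lowered.

In this paper we answer all three questions. For each of these dictionaries, if $\mathrm{OPT}\ge1/k$, we find a member of fidelity at least $\mathrm{OPT}-\epsilon$ in time $2^{\mathrm{poly}(k)}\mathrm{poly}(n/\epsilon)$. Thus the time is polynomial in $n$ and $1/\epsilon$ above *every* constant threshold. With no promise, we take $k=\lceil1/\epsilon\rceil$. For Slater determinants and product states, the dependence on $k$ cannot be made polynomial unless $\mathsf{NP}\subseteq\mathsf{BQP}$ [BBK+25, PZD26].

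One step of our algorithm extends and prunes candidates as in the list decoder of Calderbank, Gilbert and Strauss [CGS06] for the Hankel code. That code is also a quadratic dictionary whose words can have large dot products. Their decoder grows candidates one step at a time, with few extensions per candidate and a test that never discards a true one. Their analysis groups the heavy words into a few clusters and then bounds each cluster.

Both parts have analogues here, each with a new ingredient. Gaussian states do not factor over modes, so our candidates specify instead the first few coordinates of the covariance matrix, in a basis learned from $\rho$. This part applies to any state, pure or mixed, in which the chosen observables have bounded fluctuations. Next, a cluster of Gaussian states has dimension of order $n^2$, so we cannot search it. We show that its heavy *stationary* states lie near a subspace of dimension $\mathrm{poly}(k)$. Finally, near each of them the fidelity is strongly concave in all but $O(k^2)$ directions, which gives the polynomial dependence on $1/\epsilon$.

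Section 2 contains preliminaries and a discussion of related work. Section 3 studies stationary states. Section 4 gives the list decoder and ends with the main result, Theorem 23. Section 5 gives corollaries and directions for improvement.

## 2. Preliminaries

### 2.1. Fermions

The facts stated here without proof are standard; see [WHLB23]. Dot products $\langle\cdot,\cdot\rangle$ are conjugate-linear in the first argument.

Let $a_1,\dots,a_n$ be fermionic annihilation operators. Put $\gamma_{2j-1}=a_j+a_j^\dagger$ and $\gamma_{2j}=-i(a_j-a_j^\dagger)$. Under the Jordan–Wigner map, the operators $-i\gamma_a\gamma_b$ with $a<b$ are Pauli operators on $n$ qubits. For antisymmetric $2n\times2n$ matrices, write
$$P_X=-i\sum_{a<b}X_{ab}\gamma_a\gamma_b,\qquad X\cdot Y=\sum_{a<b}X_{ab}Y_{ab},\qquad \|X\|^2=\sum_{a<b}|X_{ab}|^2 .$$
The *covariance matrix* $\Gamma(\varphi)$ of a unit vector $\varphi$ is defined by $\langle\varphi,P_X\varphi\rangle=X\cdot\Gamma(\varphi)$.

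**Definition 1.** A unitary $U$ is *Gaussian* if $U^\dagger\gamma_aU=\sum_bQ_{ab}\gamma_b$ for a real orthogonal $Q$. A *Gaussian state* is the image of the vacuum under a Gaussian unitary.

Gaussian unitaries have circuits of size $O(n^2)$. For real $X$, the unitary $e^{iP_X}$ is Gaussian, with $Q=e^{2X}$, and it sends $\Gamma$ to $e^{2X}\Gamma e^{-2X}$. The map $\varphi\mapsto\Gamma(\varphi)$ is a bijection from Gaussian states, up to phase, to antisymmetric orthogonal matrices. We describe Gaussian states by these matrices, and we put $\mathrm{dist}(\varphi,\varphi')=\|\Gamma(\varphi)-\Gamma(\varphi')\|$.

If $\varphi$ is the image of the vacuum under $U$, we work in a *frame* of $\varphi$ by renaming $Ua_jU^\dagger$ as $a_j$. Then $\varphi$ is the vacuum, and all matrices are conjugated by one orthogonal matrix.

**Lemma 2.** *Work in a frame of a Gaussian state with covariance matrix $\Gamma$. For complex antisymmetric $X$,*
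$$P_X=X\cdot\Gamma+\sum_{i,j}h_{ij}a_i^\dagger a_j+\sum_{i<j}z_{ij}a_i^\dagger a_j^\dagger+\sum_{i<j}y_{ij}a_ja_i,$$
*where $h,z,y$ are linear in $X$, with $\|h\|_F\le3\|X\|$ and $\|z\|,\|y\|\le2\|X\|$. For real $X$, the matrix $h$ is Hermitian, $y=\bar z$, and the following hold.*

- *If $X$ commutes with $\Gamma$, then $z=0$.*
- *If $X$ anticommutes with $\Gamma$, then $X\cdot\Gamma=0$, $h=0$, $\|z\|^2=2\|X\|^2$, and $z(\Gamma X)=-iz(X)$.*

*Proof.* In the frame, $\Gamma$ is a direct sum of copies of $\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. The $i$th diagonal $2\times2$ block of $X$ contributes $X_{2i-1,2i}(1-2a_i^\dagger a_i)$. If block $(i,j)$, with $i<j$, is $\begin{pmatrix}p&q\\r&t\end{pmatrix}$, substitution gives
$$z_{ij},\,y_{ij}=(q+r)\mp i(p-t),\qquad h_{ij},\,h_{ji}=(r-q)\mp i(p+t).$$
The bounds follow from Cauchy–Schwarz. Commuting with $\Gamma$ means that $p=t$ and $q=-r$ in every block. Anticommuting means that $p=-t$ and $q=r$, and then multiplication by $\Gamma$ replaces $(p,q)$ by $(q,-p)$. ∎

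In particular, every Gaussian state $\varphi$ satisfies, for real $X$,
$$\|(P_X-X\cdot\Gamma(\varphi))\varphi\|=\|z\|\le2\|X\|.\tag{1}$$

**Lemma 3.** *Let $\varphi,\varphi_0$ be Gaussian states at distance $d$. Let $N=\sum_ja_j^\dagger a_j$ in a frame of $\varphi_0$. Then $\langle\varphi,N\varphi\rangle=d^2/4$ and $\|(N+2)\varphi\|\le(d+2)^2$. For every state $\rho$,*
$$|\langle\varphi,\rho\varphi\rangle-\langle\varphi_0,\rho\varphi_0\rangle|\le d/2.$$

*Proof.* Let $\Gamma,\Gamma_0$ be the covariance matrices. We have $N=(n-P_{\Gamma_0})/2$ and $\|\Gamma\|^2=\|\Gamma_0\|^2=n$, which gives the mean. Since $\varphi$ is an eigenvector of $P_\Gamma$, the variance of $N$ in $\varphi$ equals that of $P_{\Gamma_0-\Gamma}/2$. This is at most $d^2$ by (1), so $\|(N+2)\varphi\|\le 2+d^2/4+d$. Finally, $1-|\langle\varphi,\varphi_0\rangle|^2\le\langle\varphi,N\varphi\rangle$, so the two states have trace distance at most $d/2$. ∎

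### 2.2. Definitions of the dictionaries

**Definition 4.** Let $\mathcal G$ be the set of Gaussian states. Given a partition of the modes into groups and a particle number for each group, let $\mathcal S$ be the set of Gaussian states having exactly those particle numbers. Throughout, $\mathcal D$ is $\mathcal G$ or $\mathcal S$, and
$$F(\varphi)=\langle\varphi,\rho\varphi\rangle,\qquad \mathrm{OPT}=\max_{\varphi\in\mathcal D}F(\varphi).$$
For a fixed positive integer $k$, a pure or mixed state $\sigma$ is *heavy* if $\|\sqrt\rho\sqrt\sigma\|_1^2\ge1/k$. For a pure state this reads $F(\varphi)\ge1/k$.

Let $J_\alpha$ be the covariance matrix of the vacuum on group $\alpha$, padded with zeros. The particle number of that group is an affine function of $P_{J_\alpha}$. A Gaussian state is an eigenvector of $P_{J_\alpha}$ exactly when its covariance matrix commutes with $J_\alpha$. The members of $\mathcal S$ are the products of one Slater determinant for each group.

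When $\mathcal D=\mathcal S$, we measure the particle numbers of the groups on every copy and forget the outcomes. This does not change $F$ on $\mathcal S$. So in this case we assume that $\rho$ commutes with every $P_{J_\alpha}$.

To *round* a real antisymmetric $Y$ to $\mathcal D$ is to find a member whose covariance matrix is nearest to $Y$. This amounts to maximizing $\langle\varphi,P_Y\varphi\rangle$, and it takes polynomial time. For $\mathcal G$, bring $Y$ to its block diagonal normal form. For $\mathcal S$, diagonalize the restriction of $h$ to each group and occupy the top orbitals. If $Y$ is within $r$ of $\Gamma(\varphi)$ for some $\varphi\in\mathcal D$, then its rounding is within $2r$ of $\varphi$.

For $\varphi\in\mathcal D$, let $T_\varphi$ be the space of real antisymmetric matrices that anticommute with $\Gamma(\varphi)$ and, if $\mathcal D=\mathcal S$, commute with every $J_\alpha$. Then $e^{iP_X}\varphi\in\mathcal D$ for all $X\in T_\varphi$.

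**Lemma 5.** *If $\varphi,\varphi'\in\mathcal D$ are at distance $d\le1/2$, then, up to phase, $\varphi'=e^{iP_X}\varphi$ for some $X\in T_\varphi$ with $\|X\|\le d$.*

*Proof.* Let $\Gamma,\Gamma'$ be the covariance matrices, and put $Q=\Gamma'\Gamma^{-1}$. Then $Q$ is orthogonal, $\|Q-I\|_F=\sqrt2\,d<1$, and $\Gamma Q\Gamma^{-1}=Q^{-1}$. So $X=\frac14\log Q$ is antisymmetric and anticommutes with $\Gamma$. It also commutes with everything that commutes with both $\Gamma$ and $\Gamma'$. We have $e^{2X}\Gamma e^{-2X}=Q\Gamma=\Gamma'$. The norm bound follows from $|\theta|\le\frac\pi2|e^{i\theta}-1|$ for $|\theta|\le\pi$. ∎

### 2.3. Computational tools

As usual, we carry out linear algebra with polynomially many bits and suppress the exponentially small rounding errors. We use three known tools.

**Lemma 6.** *After measuring $\mathrm{poly}(n/\eta)$ copies of $\rho$ one at a time, we have, with probability $0.99$, a classical procedure that computes $F(\varphi)$ to within $\eta$ for every Gaussian $\varphi$. The measurements and each evaluation take time $\mathrm{poly}(n/\eta)$.*

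*Proof.* Wan, Huggins, Lee and Babbush [WHLB23] give an efficient randomized measurement of one copy with the following property. For any Gaussian $\varphi$, its outcome yields, in polynomial time, an unbiased estimate of $F(\varphi)$ with variance $\mathrm{poly}(n)$.

Given a query $\varphi$, round the entries of $\Gamma(\varphi)$ to multiples of $\eta/(4n)$ and round the result to $\mathcal G$. By Lemma 3, this changes $F$ by at most $\eta/2$. The result lies in a fixed set of size $\exp(O(n^2\log(2n/\eta)))$. Take medians of means, with a union bound over this set. ∎

**Lemma 7.** *Let $H$ be a real combination of at most $L$ Pauli operators, with coefficients at most $L$ in magnitude. Let $g:\mathbb R\to[0,1]$ be $L$-Lipschitz and efficiently computable. The measurement with Kraus operators $g(H)$ and $\sqrt{I-g(H)^2}$ can be performed to error $\eta$ in time $\mathrm{poly}(nL/\eta)$.*

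*Proof.* This is the construction of [HHL09], with $e^{itH}$ simulated by a product formula [Llo96]. Use phase estimation to write down an approximate eigenvalue $x$, rotate an ancilla to $g(x)|0\rangle+\sqrt{1-g(x)^2}|1\rangle$, and undo the phase estimation. The ancilla state is Hölder continuous in $x$, so polynomial precision gives error $\eta$ on each eigenspace of $H$. With exact simulation the circuit preserves these eigenspaces, so the bound holds in operator norm. The simulation error can be made equally small. ∎

We use polynomially many such measurements. By taking $\eta$ small enough, we may treat them as exact, at a negligible cost in failure probability.

**Theorem 8** ([Ren92]). *Consider $m$ inequalities of degree at most $L\ge2$ in $q$ real variables, with rational coefficients of total bit length $B$. Their feasibility can be decided in time $\mathrm{poly}(B)\,(mL)^{O(q)}$.*

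### 2.4. Related work

The closest work is [PZD26], discussed above. It runs in time $n^{\mathrm{poly}(p,1/\epsilon)}$ for $p$ particles, by searching the span of the highly occupied orbitals. It also uses a Brillouin-type stationarity condition, to show that stationary points of fidelity above $2/3$ are optimal. Our Lemma 11 combines these two ideas in the frame of a cluster center. Exactly Gaussian states can be learned efficiently [AG23, BMEL25], and [BMEL25] tolerates noise that is inverse polynomial in $n$. That classical shadows give polynomial copy complexity for our problem, with exponential time, is noted in [Sen26].

For product states, [BBK+25] also maintains a cover of the heavy states, which it extends one qubit at a time. Bao, Helsen and Nguyen [BHN26] improve the time to $2^{\mathrm{poly}(1/\epsilon)}\mathrm{poly}(n)$. There are agnostic algorithms for stabilizer states [CGYZ25], matrix product states [CC26] and bosonic Gaussian states [ACC+26].

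As for techniques, extending and pruning candidates goes back to [GL89, KM91], on which [CGS06] builds. Theorem 20 is a quantum form of list-decodable mean estimation [CSV17]. Algorithm 17 is modeled on the classical subspace filter of [DKK+21], and Lemma 15 is a variant of the quantum union bound [Gao15]. Proposition 22 is an algorithmic Lyapunov–Schmidt reduction.

## 3. Stationary Gaussian states

### 3.1. Stationarity

**Definition 9.** A Gaussian state $\varphi$ is *stationary* if $\langle\varphi,Z\rho\varphi\rangle=F(\varphi)\langle\varphi,Z\varphi\rangle$ for every $Z$ in the complex span of $I$ and the operators $P_X$.

This span contains $a_i^\dagger a_j$ and $a_ja_i$ in every frame.

**Lemma 10.** *Every maximizer $\varphi$ of $F$ over $\mathcal D$ is stationary.*

*Proof.* It suffices to treat $Z=P_X$ with $X$ real. Put $\Gamma=\Gamma(\varphi)$.

If $\mathcal D=\mathcal S$, the unitaries $\exp(i\sum_\alpha\theta_\alpha P_{J_\alpha})$ multiply $\varphi$ and $\rho\varphi$ by the same phase. Averaging $P_X$ over conjugation by them changes neither side of the identity. So in this case we may assume that $X$ commutes with every $J_\alpha$.

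Write $X=X_++X_-$, where $X_\pm=(X\pm\Gamma X\Gamma^{-1})/2$. By Lemma 2, $\varphi$ is an eigenvector of $P_{X_+}$, so the identity holds for $X_+$.

Both $X_-$ and $\Gamma X_-$ lie in $T_\varphi$. For $Y\in T_\varphi$, the derivative of $F(e^{itP_Y}\varphi)$ at $t=0$ is $2\,\mathrm{Im}\langle P_Y\varphi,\rho\varphi\rangle$, and it must vanish. Since $P_{\Gamma X_-}\varphi=-iP_{X_-}\varphi$, we get $\langle P_{X_-}\varphi,\rho\varphi\rangle=0$. Also $\langle\varphi,P_{X_-}\varphi\rangle=0$, so the identity holds for $X_-$. ∎

### 3.2. Example

Let $\rho$ be the vacuum. By Lemma 3, every Gaussian state within distance 1 of the vacuum has fidelity at least $1/2$. So for $k=2$ the heavy states already fill a ball of dimension $n(n-1)$. On the other hand, $N\rho\varphi=0$ for every $\varphi$. Taking $Z=N$ in Definition 9 shows that the only heavy stationary state is the vacuum itself.

### 3.3. Properties of the fidelity

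The next lemma generalizes the example. It plays the role that the count of low-rank Hankel matrices plays in [CGS06].

Fix a Gaussian state $\varphi_0$ and work in its frame. For complex vectors $u$ and $y$, put $a_u=\sum_ju_ja_j$ and $B_y=\sum_{i<j}y_{ij}a_ja_i$. Define positive semidefinite Hermitian forms by
$$G_1(u)=\mathrm{Tr}\big(\rho\,a_u^\dagger(N+1)^{-1}a_u\big),\qquad G_2(y)=\mathrm{Tr}\big(\rho\,B_y^\dagger(N+2)^{-2}B_y\big).$$
On states with $m\ge1$ particles, these two operators equal $a_u^\dagger a_u/m$ and $B_y^\dagger B_y/m^2$. Their sums over the standard basis vectors $u$ and $y$ are $1$ and $\binom m2/m^2$. Thus both forms have trace at most 1.

**Lemma 11.** *Let $0<\beta\le1$. For $e=1,2$, let $U_e$ be a complex subspace of dimension at most $1/\beta$ such that $G_e\le3\beta$ on unit vectors orthogonal to $U_e$. From $U_1$ and $U_2$ we can compute a real subspace $W$, of dimension at most $3/\beta^2$, with the following property. If $\varphi$ is heavy and stationary and $\mathrm{dist}(\varphi,\varphi_0)\le R$, then $\Gamma(\varphi)-\Gamma(\varphi_0)$ is within $18(R+2)^2\sqrt{\beta k}$ of $W$.*

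*Proof.* Put $\xi=\rho\varphi/F(\varphi)$. By Cauchy–Schwarz, $|\langle\chi,\rho\varphi\rangle|^2\le\langle\chi,\rho\chi\rangle F(\varphi)$ for all $\chi$. Hence $\xi\xi^\dagger\preceq k\rho$.

Let $C_{ij}=\langle\varphi,a_i^\dagger a_j\varphi\rangle$, and let $D_{ij}=\langle\varphi,a_i^\dagger a_j^\dagger\varphi\rangle$ for $i<j$. Stationarity lets us replace the second $\varphi$ by $\xi$ in such expectations. By Cauchy–Schwarz,
$$|(Cu)_i|^2=\big|\big\langle(N+1)^{1/2}a_i\varphi,\,(N+1)^{-1/2}a_u\xi\big\rangle\big|^2\le k\,\|(N+1)^{1/2}a_i\varphi\|^2\,G_1(u),$$
$$|\langle D,y\rangle|^2=\big|\big\langle(N+2)\varphi,\,(N+2)^{-1}B_y\xi\big\rangle\big|^2\le k\,\|(N+2)\varphi\|^2\,G_2(y).$$

Let $\Pi_e$ be the projection onto $U_e$, and put $\nu=(R+2)^2\sqrt{3\beta k}$. By the first inequality, row $i$ of $C(I-\Pi_1)$ has squared norm at most $3\beta k\|(N+1)^{1/2}a_i\varphi\|^2$. These bounds sum to $3\beta k\|N\varphi\|^2$, which is at most $\nu^2$ by Lemma 3. Since $C$ is Hermitian, $\|C-\Pi_1C\Pi_1\|_F\le2\nu$. The second inequality gives $\|D-\Pi_2D\|\le\nu$.

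By Lemma 2, for real $X$,
$$X\cdot(\Gamma(\varphi)-\Gamma(\varphi_0))=\sum_{i,j} h_{ij}C_{ij}+2\,\mathrm{Re}\sum_{i<j} z_{ij}D_{ij}.$$
This defines a real-linear map on all pairs $(C,D)$ with $C$ Hermitian. The image of a pair has norm at most $3\|C\|_F+4\|D\|$. Let $W$ be the image of the pairs with $C=\Pi_1C\Pi_1$ and $D\in U_2$. Its dimension is at most $\beta^{-2}+2\beta^{-1}$, and the distance in question is at most $10\nu$. ∎

We also need the local shape of $F$.

**Lemma 12.** *Let $\varphi\in\mathcal D$, and put $f(X)=\langle\varphi,e^{-iP_X}\rho\,e^{iP_X}\varphi\rangle$. This is an entire function on the complexification of $T_\varphi$.*

- *We have $|f(X)|\le4$ whenever $\|X\|\le1/12$.*
- *If $F(\varphi)\ge1/(2k)$, then the Hessian of $f$ at $0$ has at most $800k^2$ eigenvalues greater than $-1/k$.*

*Proof.* Work in a frame of $\varphi$. By Lemma 2 and linearity, $P_X=B_{\bar z}^\dagger+B_y$. If $\chi$ has at most $m$ particles, then
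$$\|B_y\chi\|^2\le\|y\|^2\sum_{i<j}\|a_ja_i\chi\|^2\le\tfrac12m^2\|y\|^2\|\chi\|^2 .$$
Taking adjoints gives the same bound for $B_{\bar z}^\dagger$, with $m+2$ in place of $m$ and $z$ in place of $y$. The vector $P_X^j\varphi$ has at most $2j$ particles, so $\|P_X^{j+1}\varphi\|\le6(j+1)\|X\|\,\|P_X^j\varphi\|$. For $\|X\|\le1/12$, it follows that $\|e^{iP_X}\varphi\|\le\sum_j(6\|X\|)^j\le2$. The same holds for $\bar X$, and this proves the first claim.

Now let $X$ be real, and write $B=B_{\bar z}$. Then $P_X\varphi=B^\dagger\varphi$ and $P_X^2\varphi=\|z\|^2\varphi+(B^\dagger)^2\varphi$. So the quadratic term of $f$ is
$$-F(\varphi)\|z\|^2+\langle B^\dagger\varphi,\rho B^\dagger\varphi\rangle-\mathrm{Re}\langle\rho\varphi,(B^\dagger)^2\varphi\rangle .$$

The second summand is a positive semidefinite Hermitian form in $z$ of trace at most 1. It is at most $\|z\|^2/(8k)$ on a subspace of complex codimension at most $8k$.

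The third summand is $-\mathrm{Re}\,z^TEz$, where $E_{ij,lm}=\langle\rho\varphi,a_i^\dagger a_j^\dagger a_l^\dagger a_m^\dagger\varphi\rangle$. Each set of four modes occurs in six entries, so $\|E\|_F^2\le6$. At most $384k^2$ singular values of $E$ exceed $1/(8k)$. Hence this summand is at most $\|z\|^2/(8k)$ on a subspace of complex codimension at most $384k^2$.

Therefore the quadratic term is at most $-\|z\|^2/(4k)=-\|X\|^2/(2k)$ on a subspace of $T_\varphi$ of real codimension at most $800k^2$. The Hessian form is twice the quadratic term. ∎

## 4. Fast list decoding of Gaussian states

In this section we give the algorithm. It has three steps.

1. We find $\mathrm{poly}(k)$ clusters, of radius $\mathrm{poly}(k)$, that contain all heavy Gaussian states.
2. We cover the heavy stationary states in each cluster by small balls.
3. We optimize in each small ball.

The first step uses only (1), so we present it more generally. Let $P_1,\dots,P_M$ be Hermitian Pauli operators on $n$ qubits. For $v\in\mathbb R^M$, put $P_v=\sum_iv_iP_i$, so that $\|P_v\|\le\sqrt M\|v\|$. The *mean* of a state $\sigma$ is the vector $\mu$ with $\mu_i=\mathrm{Tr}(\sigma P_i)$. Fix $s\ge1$.

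**Definition 13.** A state $\sigma$ with mean $\mu$ is a *target* if it is heavy and
$$\mathrm{Tr}\big(\sigma(P_v-\mu\cdot v)^2\big)\le s^2\|v\|^2\quad\text{for all }v\in\mathbb R^M.$$
A *filter* is a sequence of operators $0\preceq A_t\preceq I$, written as a product $A=A_T\cdots A_1$. Its *weight* is $w(A)=\mathrm{Tr}(A\rho A^\dagger)$. Its *damage* to $\sigma$ is $\sum_t\mathrm{Tr}(\sigma(I-A_t))$.

All our factors have the form $g(H)$ of Lemma 7. If we perform the measurements in order, a copy of $\rho$ passes all of them with probability $w(A)$, and it is then in the state $\rho_A=A\rho A^\dagger/w(A)$. Our candidates will be filters. Ideally, we would test them as follows.

**Criterion 14.** *Keep $A$ if and only if its damage to some target is at most $1/(4k)$.*

We do not know the targets, so we relax this test. Fix a purification $\psi$ of $\rho$ on $2n$ qubits. By Uhlmann's theorem, each target has a purification $\varphi$ with $|\langle\varphi,\psi\rangle|^2\ge1/k$.

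**Lemma 15.** *If the damage of $A$ to this target is at most $1/(4k)$, then $w(A)\ge|\langle\varphi,A\psi\rangle|^2\ge1/(4k)$.*

*Proof.* Put $e_t=\varphi-A_tA_{t+1}\cdots A_T\varphi$ and $e_{T+1}=0$. Then $e_t=(I-A_t)\varphi+A_te_{t+1}$. In an eigenbasis of $A_t$, each coordinate of $e_t$ is a convex combination of the corresponding coordinates of $\varphi$ and $e_{t+1}$. By convexity,
$$\|e_t\|^2\le\langle\varphi,(I-A_t)\varphi\rangle+\|e_{t+1}\|^2 .$$
Summing gives $\|\varphi-A^\dagger\varphi\|^2\le1/(4k)$. Thus $|\langle A^\dagger\varphi,\psi\rangle|\ge k^{-1/2}-(4k)^{-1/2}=(4k)^{-1/2}$. Finally, $w(A)=\|A\psi\|^2$. ∎

So the next test keeps everything that Criterion 14 keeps. It can be implemented by sampling.

**Criterion 16.** *Keep $A$ if $w(A)\ge1/(4k)$. Drop $A$ if $w(A)<1/(8k)$. Either answer is allowed in between.*

We will make polynomially many tests and estimates, each on fresh copies. By Hoeffding's inequality and a union bound, polynomially many copies make them all correct with high probability. We assume from now on that they are.

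If we tested all $M$ coordinates of the mean, the damage would grow with $M$. So we first find the few coordinates that matter. Put
$$\ell=\lceil\ln(5k)\rceil,\qquad K=144k^2\ell,\qquad b=s\sqrt{8kK}.$$

**Algorithm 17.** Start with the empty filter $A$. Repeat the following at most $2M\ell$ times.

- If Criterion 16 drops $A$, report that there is no target.
- Estimate the matrix $(\mathrm{Re}\,\mathrm{Tr}(\rho_AP_iP_j))_{ij}$ to within $1/2$ in operator norm, and add $\frac32s^2I$. This gives a symmetric matrix $S$ with
$$\mathrm{Tr}(\rho_AP_v^2)+s^2\|v\|^2\le v^TSv\le\mathrm{Tr}(\rho_AP_v^2)+2s^2\|v\|^2 .\tag{2}$$
Let $\lambda_1\ge\lambda_2\ge\cdots$ be its eigenvalues, with orthonormal eigenvectors $v_1,v_2,\dots$.
- Let $d$ be the number of eigenvalues that are at least $Ks^2$. If $d<K$, return $A$ and $v_1,\dots,v_d$.
- Otherwise, put $H=\frac1K\sum_{i\le K}P_{v_i}^2/\lambda_i$ and replace $A$ by $(I-H/M)A$.

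If the rounds run out, report that there is no target. ∎

Since $0\preceq H\preceq MI$, each new factor lies between $0$ and $I$.

**Lemma 18.** *If there is a target, Algorithm 17 returns a filter. For every target, the damage of this filter is at most $1/(8k)$, and the mean is within $b$ of the span of $v_1,\dots,v_d$.*

*Proof.* Fix a target $\sigma$, with mean $\mu$ and purification $\varphi$. Consider a round that starts with damage at most $1/(8k)$. By Lemma 15, $A$ is kept, and $\chi=A\psi/\|A\psi\|$ satisfies $|\langle\varphi,\chi\rangle|^2\ge1/(4k)$. For every $v$,
$$(\mu\cdot v)\langle\varphi,\chi\rangle=\langle\varphi,P_v\chi\rangle-\langle(P_v-\mu\cdot v)\varphi,\chi\rangle .$$
With (2), this gives
$$(\mu\cdot v)^2\le4k\big(\|P_v\chi\|+s\|v\|\big)^2\le8k\,v^TSv.$$
Taking $v=S^{-1}\mu$, we get
$$\sum_i(\mu\cdot v_i)^2/\lambda_i\le8k.\tag{3}$$

Suppose the round adds a factor. By (3) and (2),
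$$\mathrm{Tr}(\sigma H)\le\frac1K\sum_{i\le K}\frac{(\mu\cdot v_i)^2+s^2}{\lambda_i}\le\frac{9k}K,\qquad \mathrm{Tr}(\rho_AH)\ge1-\frac2K\ge\frac12 .$$
So the damage grows by at most $9k/(KM)$. Since $(I-H/M)^2\preceq I-H/M$, the weight is multiplied by at most $1-1/(2M)$.

By induction, the damage never exceeds $18k\ell/K=1/(8k)$. If all $2M\ell$ rounds added a factor, the weight would fall to at most $e^{-\ell}\le1/(5k)$, contradicting Lemma 15. So the algorithm returns. In its last round, (3) gives $\sum_{i>d}(\mu\cdot v_i)^2\le8kKs^2=b^2$. ∎

Next we determine the remaining $d$ coordinates, one at a time. For a *shift* $r\in\{0,\dots,K-1\}$, cut the real line at the points of $4b(r+K\mathbb Z)$. This gives *cells* of length $4Kb$. For a cell $J$, put
$$g_J(x)=\min\{1,\ \mathrm{dist}(x,\mathbb R\setminus J)/b\}.$$

**Algorithm 19.** Run Algorithm 17. If it reports no target, output the empty list. Otherwise, do the following for each shift.

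- Start with the single candidate $A$.
- For $j=1,\dots,d$, extend every candidate $A'$ to $g_J(P_{v_j})A'$, for all cells $J$ that meet $[-\sqrt M,\sqrt M]$. Retain the extensions that pass Criterion 16.
- For each final candidate, output $\sum_jc_jv_j$, where $c_j$ is the midpoint of its $j$th cell. ∎

**Theorem 20.** *Algorithm 19 measures one copy at a time and runs in time $\mathrm{poly}(n,M,k,s)$. With probability $0.99$, it outputs at most $8kK$ vectors, and the mean of every target is within $R=3K^{3/2}b$ of one of them.*

Note that $R=s\cdot\mathrm{poly}(k)$ does not depend on $n$ or $M$.

*Proof.* We first bound the number of candidates. Each has $O(\sqrt M)$ extensions. For a fixed shift, $\sum_Jg_J^2\le1$, so the weights of the extensions of $A'$ sum to at most $w(A')$. This holds even though the operators $P_{v_j}$ need not commute. Thus the total weight at each level is at most 1, and at most $8k$ candidates are retained. The bounds on time and list size follow.

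Now fix a target with mean $\mu$. Each of the $d<K$ numbers $\mu\cdot v_j$ is at distance less than $2b$ from a cut point for at most one shift. Choose a shift for which this never happens, and let $J_j$ be the cell containing $\mu\cdot v_j$. This cell meets $[-\sqrt M,\sqrt M]$, and $g_{J_j}=1$ at all points within $b$ of $\mu\cdot v_j$.

By Chebyshev's inequality, the factor $g_{J_j}(P_{v_j})$ adds damage at most $s^2/b^2=1/(8kK)$. Together with Lemma 18, every candidate along this sequence of cells has damage at most $1/(4k)$. By Lemma 15, all of them are retained. The resulting vector is within $2Kb\sqrt d+b\le R$ of $\mu$. ∎

We return to fermions for the second step.

**Proposition 21.** *Let $0<\delta<1$. With probability $0.98$, we can find a list of members of $\mathcal D$ that contains a state within distance $\delta$ of every heavy stationary member of $\mathcal D$. This takes $\mathrm{poly}(nk/\delta)$ copies and quantum gates, and classical time $2^{\mathrm{poly}(k/\delta)}\mathrm{poly}(n)$.*

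*Proof.* Apply Theorem 20 to the operators $-i\gamma_a\gamma_b$ with $s=2$. By (1), every heavy Gaussian state is a target. Round each output to $\mathcal G$. Then every heavy Gaussian state is within $2R$ of one of the resulting centers.

Fix a center $\varphi_0$, and define $\beta$ by $18(2R+2)^2\sqrt{\beta k}=\delta/4$. Estimate the matrices of $G_1$ and $G_2$ by Hermitian matrices, to within $\beta$ in operator norm. To estimate an entry, change to the frame of $\varphi_0$ and measure $N$, with outcome $m$. Then measure a Pauli term of the relevant product of creation and annihilation operators, and divide the result by $m$ or $m^2$. Record zero if $m=0$. This is valid because the products commute with $N$.

Let $U_e$ be spanned by the eigenvectors of the estimate of $G_e$ with eigenvalue at least $2\beta$. Then $G_e\ge\beta$ on unit vectors in $U_e$, so $\dim U_e\le1/\beta$ by the trace bound. Also $G_e\le3\beta$ on unit vectors orthogonal to $U_e$.

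Lemma 11, with radius $2R$, now gives a subspace $W$ of dimension $\mathrm{poly}(k/\delta)$. Take a grid that is a $(\delta/4)$-net of the ball of radius $2R$ in $W$. It has $2^{\mathrm{poly}(k/\delta)}$ points. Add $\Gamma(\varphi_0)$ to each point. If $\varphi$ is heavy, stationary and within $2R$ of $\varphi_0$, then one of these matrices is within $\delta/2$ of $\Gamma(\varphi)$. Round all of them to $\mathcal D$. ∎

Taking $\delta$ of order $\epsilon$ would already give time $2^{\mathrm{poly}(1/\epsilon)}\mathrm{poly}(n)$. The third step lets us take $\delta$ independent of $\epsilon$.

**Proposition 22.** *There is an absolute constant $0<c\le1/2$ with the following property. Let $f$ be entire on $\mathbb C^m$ and real on $\mathbb R^m$, with $|f(x)|\le4$ for $\|x\|\le1/12$. Suppose that $\nabla^2f(0)$ has at most $800k^2$ eigenvalues greater than $-1/k$, and that $f$ has a real critical point $x^*$ with $\|x^*\|\le\delta=c/k^3$. Given values of $f$ at real points to accuracy $1/\mathrm{poly}(mk/\epsilon)$, we can find a real $x$ with $f(x)\ge f(x^*)-\epsilon$ in time $2^{\mathrm{poly}(k)}\mathrm{poly}(m/\epsilon)$.*

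*Proof.* Apply Cauchy's estimates along at most three unit directions at a time. They show that, on the complex ball of radius $1/24$, the first three derivatives of $f$ have norm at most $C=4\cdot72^3$ as multilinear forms. So finite differences give gradients and Hessians to any inverse polynomial accuracy.

Compute a real symmetric $\widehat E$ within $1/(8k)$ of $\nabla^2f(0)$ in operator norm. Let $U$ be the span of its eigenvectors with eigenvalue greater than $-1/(2k)$. By Weyl's inequality, $q=\dim U\le800k^2$. Write $x=(u,t)$ in orthonormal coordinates on $U$ and $U^\perp$. Let $E$ be the restriction of $\widehat E$ to $U^\perp$, so that $\|E^{-1}\|\le2k$.

We first eliminate $t$. Put
$$\Phi_u(t)=t-E^{-1}\nabla_tf(u,t),\qquad r=\frac1{48Ck},\qquad r'=\frac r{8Ck}.$$
Choose $c$ so that $\delta\sqrt{800k^2}\le r'/4$. Let $u$ and $t$ be complex, with $\|u\|\le r'$ and $\|t\|\le r$. Then
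$$\|\nabla_t^2f(u,t)-E\|\le\frac1{8k}+2Cr\le\frac1{4k},$$
so $\Phi_u$ is $\frac12$-Lipschitz. Since $\nabla f(x^*)=0$, we also have $\|\Phi_u(0)\|\le2kC(r'+\delta)\le r/2$. Thus $\Phi_u$ is a contraction of the ball $\|t\|\le r$ into itself.

Its unique fixed point $t(u)$ is the uniform limit of the iterates starting from $0$. So $t(u)$ is holomorphic for $\|u\|<r'$, and real for real $u$. The function $g(u)=f(u,t(u))$ is holomorphic there, with $|g|\le4$. If $x^*=(u^*,t^*)$, uniqueness gives $t(u^*)=t^*$, and hence $g(u^*)=f(x^*)$.

For real $u$, run the iteration with gradients accurate to $\eta$, projecting onto the ball after each step. After $j$ steps the error is at most $2^{-j}r+4k\eta$. So we can compute $t(u)$ and $g(u)$ to any inverse polynomial accuracy in polynomial time. If $q=0$, we are done.

It remains to maximize $g$ over the cube $[-\delta,\delta]^q$, which contains $u^*$. Put $\epsilon'=\epsilon/24$. Points of the cube have norm at most $r'/4$, so the Taylor term of $g$ of degree $j$ is at most $4\cdot4^{-j}$ there. Hence a real polynomial $p_0$ of degree $L=O(\log(2/\epsilon))$ is within $\epsilon'$ of $g$ on the cube.

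Take the grid of mesh $\delta/(qL^2)$ in the cube. It has $(2qL^2+1)^q$ points. For a polynomial $p$ of degree at most $L$, Markov's inequality for derivatives bounds each partial derivative on the cube by $(L^2/\delta)\max_{\text{cube}}|p|$. Moving to the nearest grid point changes $p$ by at most half of this maximum. Therefore
$$\max_{\text{cube}}|p|\le2\max_{\text{grid}}|p|.$$

Compute $g$ to within $\epsilon'$ on the grid. By linear programming, find a polynomial $p$ of degree at most $L$ within $3\epsilon'$ of these values; $p_0$ shows that one exists. Then $|p-p_0|\le5\epsilon'$ on the grid, so $|p-g|\le11\epsilon'$ on the cube.

Use Theorem 8, with bisection on the value and then on the coordinates, to find a point $u$ that maximizes $p$ on the cube to within $\epsilon'$. Then $g(u)\ge g(u^*)-23\epsilon'$. Output $(u,t)$, where $t$ is within $\epsilon'/C$ of $t(u)$.

The time is $(qL)^{O(q)}\mathrm{poly}(mk/\epsilon)$. Since $L^j\le j!\,e^L$ for every $j$, the first factor is at most $2^{O(q\log 2q)}\mathrm{poly}(1/\epsilon)$. ∎

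The three steps together give our main result.

**Theorem 23.** *Let $\mathcal D$ be $\mathcal G$ or $\mathcal S$. There is an algorithm that, given $k$, $\epsilon\in(0,1)$, and copies of an arbitrary state $\rho$ on $n$ modes, outputs a state $\varphi\in\mathcal D$. If $\mathrm{OPT}\ge1/k$, then, with probability at least $0.9$,*
$$\langle\varphi,\rho\varphi\rangle\ge\mathrm{OPT}-\epsilon .$$
*The algorithm measures one copy at a time. It uses $\mathrm{poly}(n/\epsilon)$ copies and quantum gates, and classical time $2^{\mathrm{poly}(k)}\mathrm{poly}(n/\epsilon)$. With $k=\lceil1/\epsilon\rceil$, the guarantee holds for every $\rho$.*

*Proof.* If $\mathrm{OPT}<\epsilon$, any output will do. So the last sentence follows from the rest, and we may assume that $k\le\lceil1/\epsilon\rceil$.

Run Proposition 21 with $\delta=c/k^3$. Prepare the procedure of Lemma 6, with sufficiently small $\eta=1/\mathrm{poly}(n/\epsilon)$. No further copies are needed. For each $\varphi_1$ in the list, apply Proposition 22, with accuracy $\epsilon/2$, to the function $f(X)=F(e^{iP_X}\varphi_1)$ on $T_{\varphi_1}$. Abandon any run that fails or exceeds the time bound. Among the resulting states $e^{iP_X}\varphi_1$, output one with the largest estimated fidelity. If there are none, output any member of $\mathcal D$.

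Let $\varphi^*$ be a maximizer of $F$ over $\mathcal D$. It is heavy, and it is stationary by Lemma 10. So some $\varphi_1$ in the list is within $\delta$ of it. By Lemma 3, $F(\varphi_1)\ge1/(2k)$, so both parts of Lemma 12 apply to $\varphi_1$. By Lemma 5, $\varphi^*=e^{iP_{X^*}}\varphi_1$ up to phase, where $X^*\in T_{\varphi_1}$ and $\|X^*\|\le\delta$. The point $X^*$ maximizes $f$ on $T_{\varphi_1}$, so it is critical.

Thus the hypotheses of Proposition 22 hold for this run, and it finds fidelity at least $\mathrm{OPT}-\epsilon/2$. The final selection loses at most $2\eta\le\epsilon/2$. ∎

## 5. Conclusion

### 5.1. Corollaries

With a single group of modes, $\mathcal S$ is the set of Slater determinants with a given number of particles. With one particle in each group, $\mathcal S$ is the set of product states, where a qudit of dimension $d$ is written in unary on $d$ modes. Theorem 23 therefore gives the following.

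**Corollary 24.** *If $\mathrm{OPT}\ge1/k$, a Slater determinant on $n$ modes with fidelity at least $\mathrm{OPT}-\epsilon$ can be found in time $2^{\mathrm{poly}(k)}\mathrm{poly}(n/\epsilon)$, for any prescribed number of particles. The same holds for product states of $n$ qudits of dimension $d$, in time $2^{\mathrm{poly}(k)}\mathrm{poly}(nd/\epsilon)$.*

The output always lies in $\mathcal D$, so its fidelity never exceeds $\mathrm{OPT}$. Running the algorithm with accuracy $\epsilon/4$ and estimating that fidelity to within $\epsilon/4$ gives a tolerant tester.

**Corollary 25.** *For every constant $\tau>0$, we can distinguish $\mathrm{OPT}\ge\tau$ from $\mathrm{OPT}\le\tau-\epsilon$ in time $\mathrm{poly}(n/\epsilon)$.*

Theorem 20 also applies beyond free fermions.

**Corollary 26.** *Let $P_1,\dots,P_M$ be Pauli operators, each acting on at most $w$ qubits, with at most $\Delta$ of them acting on any qubit. For constant $w,\Delta,t$, we can list $\mathrm{poly}(k)$ vectors in time $\mathrm{poly}(n,M,k)$, so that the following holds with probability $0.99$. For every heavy state prepared from a product state by $t$ layers of two-qubit gates, with arbitrary connectivity, the mean is within Euclidean distance $\mathrm{poly}(k)$ of the list.*

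*Proof.* In such a state, $P_i$ and $P_j$ have covariance at most 1 in magnitude. The covariance is zero unless their backward light cones meet. For fixed $i$, this happens for at most $w\Delta4^t$ indices $j$. So the covariance matrix has norm at most $w\Delta4^t$, and Theorem 20 applies with $s^2=w\Delta4^t$. ∎

### 5.2. Improvements

We have not optimized the polynomials, and their degrees are large. Several questions remain.

- The radius in Theorem 20 is $O(sk^{9/2}\log^2(2k))$. We would like to find, in time $\mathrm{poly}(n,k)$, a Gaussian state of fidelity $1/\mathrm{poly}(k)$. Our clusters are too wide for this.
- The hardness results of [BBK+25, PZD26] show that the dependence on $k$ in Theorem 23 cannot be polynomial for $\mathcal S$ unless $\mathsf{NP}\subseteq\mathsf{BQP}$. We have not proved the corresponding statement for $\mathcal G$.
- Theorem 20 allows mixed targets, but Section 3 uses purity. We leave open the problem of finding the closest mixed Gaussian state.
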